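\documentclass[10pt,a4paper]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathbb I}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathscr R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\tw}{\mathrm{tw}}
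\newcommand{\cris}{\mathrm{cris}}
\newcommand{\ovl}{\overline}
\newcommand{\dl}{\frac{d\tau}{\tau}}

\title{Zariski density and Galois image\\ for a single $p$-adic family of finite slope Siegel modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cS$ be an irreducible component of the $\GSp_4$-eigenvariety that contains the symmetric cube of a Coleman family of positive slope. Under a genericity assumption on the residual representation, we prove that the surface $\cS$ is Zariski-dense in a six-dimensional irreducible component of the Galois deformation space. Thus one frond of the infinite fern is already dense. It follows that the traces of an arbitrarily small two-parameter family on $\cS$ generate a compact ring of Krull dimension seven, and that the family has the same Galois image as the universal deformation over that component. In particular the image contains no congruence subgroup over the coefficient ring of the family. The main step is local: we compute the limits of the dual exponential map of $\Sym^6$ along a Coleman family when the weight converges $p$-adically and tends to infinity in the real sense.
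\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

H. Hida \cite{hida}, J. Lang \cite{lang}, and Hida and Tilouine \cite{hidatil} extended the open image theorem of Ribet and Momose to ordinary families of eigenforms. In their setting the image of Galois contains a congruence subgroup over a finite extension of the Iwasawa algebra. For families of positive slope, Conti, Iovita and Tilouine \cite{cit} in genus $1$ and Conti \cite{conti} in genus $2$ found a congruence subalgebra in a Lie algebra attached to the image. Their results leave open the size of the group itself. The work of Bella\"\i che \cite{bellaiche} and of Conti, Lang and Medvedovsky \cite{clm} on two-dimensional representations indicates that this size is governed by the compact ring generated by the traces, once the determinant has been normalized. That ring is a quotient of a universal deformation ring, and to compute it is to compute the Zariski closure of the family in the deformation space.

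The closure of the union of \emph{all} finite slope families is the subject of the infinite fern of Gouv\^ea and Mazur \cite{goumaz}. Their density theorem was extended to unitary groups by Chenevier \cite{chenevier}, by Hellmann, Margerin and Schraen \cite{hms}, and by Hernandez and Schraen \cite{hersch}. These proofs move among all the refinements of the classical points, and do not keep track of the components of the eigenvariety that they visit.

Here we compute the closure of \emph{one} family of genus $2$. We treat the case at the centre of \cite{conti}, that of a family of positive slope containing a curve of symmetric cube lifts. The closure turns out to be as large as possible.

The paper has two parts. Sections \ref{prelim} to \ref{norel} concern $(\varphi,\Gamma)$-modules, and Sections \ref{global} and \ref{image} apply the local result to eigenvarieties. We now state the results.

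Let $N_0$ be an integer prime to $p$, and let $\ovl\rho_1\colon G_\Q\to\GL_2(\F)$ be the residual representation of a cuspidal eigenform of level $\Gamma_0(N_0)$. We make the following assumption.
\begin{itemize}
\item[(gen)] We have $p\geq 11$, the image of $\ovl\rho_1$ contains $\SL_2(\F_p)$, and the restriction of $\ovl\rho_1$ to the inertia group at $p$ is a twist of $\left(\begin{smallmatrix}\omega^{i+1}&*\\0&1\end{smallmatrix}\right)$ by a power of the mod $p$ cyclotomic character $\omega$, with $2\le i\le p-5$.
\end{itemize}
This holds for instance for Ramanujan's $\Delta$ and $p=17$. Let $C$ be any non-ordinary irreducible component of the eigencurve of tame level $\Gamma_0(N_0)$ with residual representation $\ovl\rho_1$. Let $\cS$ be an irreducible component of the $\GSp_4$-eigenvariety of \cite{aip} that contains the symmetric cube lift of $C$. It has dimension $2$. Let $R$ be the universal ring for the symplectic deformations of $\Sym^3\ovl\rho_1$ that are unramified outside $N_0p$ and have a fixed similitude character of finite order. Let $\fX$ be its rigid generic fibre. A twist of the Galois representation on $\cS$ has that similitude character, and it defines a morphism $\cS\to\fX$.

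\begin{thm}\label{intro1}(Theorem \ref{main})
Assume \textnormal{(gen)}. There is an irreducible component $\fX^\circ$ of $\fX$, of dimension $6$, in which the image of every non-empty open subset of $\cS$ is Zariski-dense.
\end{thm}

Let $\fp$ be the minimal prime of $R$ that corresponds to $\fX^\circ$. A family in the sense of \cite[Section 5]{conti} is a local piece of the eigenvariety, equipped with a ring $\I^\circ$ of bounded functions. This ring has Krull dimension $3$.

\begin{cor}\label{intro2}(Corollary \ref{imagecor})
Consider a family on $\cS$, however small, with its normalized Galois representation.
\begin{enumerate}[label=(\roman*)]
\item The traces generate topologically the ring $R/\fp$, which has Krull dimension $7$.
\item The image is that of the universal deformation modulo $\fp$. Every representation parametrized by $\fX^\circ$ factors through it.
\item The image contains no non-trivial congruence subgroup of $\Sp_4(B)$, for any Noetherian subring $B$ over which $\I^\circ$ is finite.
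\end{enumerate}
\end{cor}

Part (ii) applies to every Siegel eigenform on $\fX^\circ$, whatever its weight, its slope and its level at $p$. Part (iii) shows that the Lie-theoretic conclusion of \cite[Theorem 1.1]{conti} cannot be replaced by its group-theoretic analogue, although this is possible for ordinary families.

We summarize the proof of Theorem \ref{intro1}. Fix a Coleman family $\cY$ of some positive slope $\sigma$. Its member of weight $n+1$ has a second $p$-stabilization, its \emph{twin}, of slope $n-\sigma$. A theorem of Liu, Truong, Xiao and Zhao \cite{ltxz} implies that $C$ contains such a twin for all large $n$ in an arithmetic progression, if we allow finitely many choices of $\cY$ (Lemma \ref{twins}). This is our only use of the condition at $p$ in (gen). So infinitely many branches of $\cS$ cross the curve $\Sym^3\cY$ in $\fX$. For $\GL_2$ this observation would end the proof. For $\GSp_4$ it only shows that the closure of $\cS$ contains a surface of symmetric cubes. Chenevier's addition of tangent spaces is not enough either, because the symmetric cube of the eigencurve accounts for only two of the eight refinements of a classical point.

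The normal bundle of the surface of symmetric cubes is an $H^1$ of $\Sym^6$, of rank $4$. The $n$-th branch of $\cS$ defines a line in it. We prove that these lines satisfy no algebraic relation whose coefficients are analytic in $n$ (Theorem \ref{local}). Under the dual exponential map all the lines become equal, so the point is to measure the failure of this map to be continuous in $n$. We replace $n$ by $n+(p-1)kp^M$ and let $M$ tend to infinity. In the limit the dual exponential is multiplied by an explicit matrix, whose entries involve binomial coefficients and an incomplete beta integral (Proposition \ref{limit}). These matrices spread the line over a hyperplane (Lemma \ref{orbit}). An Euler factor keeps the line itself off that hyperplane (Lemma \ref{euler}), and this supplies the last dimension.

Some condition on $\cS$ is necessary, since ordinary families and families of Yoshida lifts are not dense. We expect density to hold for much more general components, and for other groups, but we do not prove this. The argument as written produces only one direction off the hyperplane, which is what a group of rank two requires.

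\bigskip

\textbf{Notations.} The field $L$ is a finite extension of $\Q_p$, with ring of integers $\cO$ and residue field $\F$. We enlarge it when needed, and all irreducible components are taken to be geometrically irreducible. The absolute value $|\cdot|$ is the $p$-adic one, with $|p|=p^{-1}$. A subset of a rigid space is Zariski-dense if no proper closed analytic subset contains it.

We write $\cR$ for the Robba ring over $L$ in the variable $\pi$, and $\cR_\Omega$ for the Robba ring over an affinoid $\Omega$. We set $t=\log(1+\pi)$. The Lie algebra of $\Gamma$ acts on a $(\varphi,\Gamma)$-module by an operator $\nabla$ over $t\,d/dt$. The rank one module attached to a character $\delta$ of $\Q_p^\times$ is $\cR(\delta)$, and the cyclotomic character corresponds to $z\mapsto z|z|$. We refer to \cite{berger,kpx} for the general theory. A subscript $n$ denotes specialization at a point $n$.

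\section{Preliminaries on $(\varphi,\Gamma)$-modules and residues}\label{prelim}

In this section we describe the dual exponential map by residues on a fixed annulus, in the spirit of \cite{berger,fontaine}.

\subsection{Families of rank two}

Let $\Omega$ be a closed disc over $L$, with coordinate $\kappa$ and with centre a positive integer $n_*$. Let $\Sigma\subset\Omega$ be the set of all sufficiently large integers congruent to $n_*$ modulo $(p-1)p^{c_0}$, for some $c_0$. We are free to remove finitely many elements from $\Sigma$.

\begin{defin}
An \emph{admissible family} is an extension of $(\varphi,\Gamma)$-modules
\[ 0\to\cR_\Omega(\delta)\to D\to\cR_\Omega\to 0 \]
such that, for every $n\in\Sigma$, the module $D_n$ is crystalline and non-split and $\delta_n(z)=z^n$ for $z\in\Z_p^\times$.
\end{defin}

Set $\alpha_n=\delta_n(p)p^{-n}$. The unit $\delta(p)$ has constant absolute value on $\Omega$, so $|\alpha_n|\to\infty$. We may therefore assume that $|\alpha_n|$ is as large as we please for all $n\in\Sigma$. Choose a basis $e,f$ of $D$ adapted to the extension, so that
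\[ \varphi e=\delta(p)e,\qquad \varphi f=f+ue,\qquad \nabla e=\kappa e,\qquad \nabla f=be \]
for some $u,b\in\cR_\Omega$. Since $\varphi$ and $\nabla$ commute,
\begin{equation}\label{comm} \delta(p)\varphi(b)-b=\nabla u+\kappa u. \end{equation}

Let $W=\Sym^6D\otimes(\det D)^{-3}$. We write its elements as binary sextics in a basis of $D$, and leave implicit the division by the cube of the determinant of that basis. A class $c\in H^1(W)$ is an extension of $\cR_\Omega$ by $W$. We lift $1\in\cR_\Omega$ to an element $\tilde 1$ of the extension and set
\[ z=\nabla\tilde 1=\sum_{j=-3}^3z_je^{3-j}f^{3+j}\in W. \]

\subsection{An annulus}

We will only handle finitely many families and classes at a time. Choose $m\geq 2$ such that all of them are defined for $|\pi|>|\zeta_{p^{m-1}}-1|$. Assume that $L$ contains $\zeta=\zeta_{p^m}$, and set
\[ Q=p^{m-1},\qquad x=\pi/(\zeta-1),\qquad s=x^{p-1}. \]
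Let $A$ be the annulus $|\zeta_{p^{m-1}}-1|<|\pi|<|\zeta_{p^{m+1}}-1|$. The circle $|x|=1$ cuts it into an inner annulus $A^-$ and an outer annulus $A^+$. We denote by $\Res^\pm$ the residues of differential forms on $A^\pm$. The Frobenius maps $A^+$ onto $A^-$ with degree $p$.

The zeros of $t$ on $A$ correspond to the primitive $p^m$-th roots of unity. There are $Q$ of them in each of the $p-1$ open unit discs centred at the roots of $s=1$, and one of them is $x=1$. Let $\tau$ be a scalar multiple of $t$ that lies in $\cO\langle x\rangle$ and reduces to $(x-x^p)^Q$. Then $|\tau|<1$ on $A^-$, $|\tau|>1$ on $A^+$, and
\begin{equation}\label{resphi}
\Res^-\dl=Q,\qquad \Res^+\dl=pQ,\qquad \Res^+\Big(\varphi(H)\dl\Big)=p\,\Res^-\Big(H\dl\Big).
\end{equation}

We write $\|\cdot\|_\varrho$ for the Gauss norm at $|x|=\varrho$, and $\|\cdot\|$ when $\varrho=1$. The norm of a form $H\,dx/x$ is that of $H$. For a meromorphic form $\eta$, let $\Res_1\eta$ be the sum of its residues in the disc $|x-1|<1$. It satisfies $|\Res_1\eta|\le\|\eta\|$.

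\begin{lemma}\label{primitive}
Let $H_E$ be analytic functions on an open annulus containing the circle $|x|=\varrho$, indexed by positive integers $E$. Suppose that their constant Laurent coefficients vanish, and that on each closed subannulus the norm of $dH_E$ grows at most exponentially in $E$. Then there is a constant $K$ such that $\|H_E\|_\varrho\le KE\|dH_E\|_\varrho+2^{-E}$.
\end{lemma}

\begin{proof}
Integration divides the coefficients of $x^{\pm l}$ by $\pm l$, and $|l|^{-1}\le l$. This bounds the terms with $l\le KE$. For large $K$, the growth assumption on two neighbouring circles bounds the remaining terms by $2^{-E}$.
\end{proof}

\subsection{The crystalline basis}

Let $n\in\Sigma$. The Frobenius has eigenvalues $\alpha_n$ and $1$ on $D_\cris(D_n)=D_n[1/t]^\Gamma$. The first eigenline is spanned by $\tau^{-n}e$. The second is spanned by a vector
\[ v=f+Y_ne,\qquad Y_n\in\cR[1/t]. \]

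\begin{lemma}\label{basis}
The function $\tau^nY_n$ is analytic on $A$. It takes the same value $\cL_n\neq 0$ at all the zeros of $\tau$ on $A$, and $y_n=Y_n-\cL_n\tau^{-n}$ is analytic on $A$. Moreover
\begin{gather}
d(\tau^nY_n)=d(\tau^ny_n)=-\tau^nb_n\dl,\label{ode}\\
(p\alpha_n-1)\,\Res^-\Big(\tau^nY_n\dl\Big)=(p-1)Q\cL_n-\Res^-\Big(\tau^nu_n\dl\Big).\label{frobres}
\end{gather}
\end{lemma}

\begin{proof}
The equation $\varphi v=v$ reads
\begin{equation}\label{phiY}\alpha_n\varphi(\tau^nY_n)-\tau^nY_n=-\tau^nu_n.\end{equation}
It extends $Y_n$ inwards, step by step, to a meromorphic function on $|\pi|>|\zeta_{p^{m-1}}-1|$. The equation $\nabla v=0$ is \eqref{ode}. Hence $\tau^nY_n$ has no poles, and is constant to order $n$ at each zero of $\tau$.

For $\gamma\in\Gamma$, the invariance of $v$ and of $\tau^{-n}e$ shows that $\tau^n$ divides $(\gamma-1)(\tau^nY_n)$. Since $\Gamma$ permutes the zeros of $\tau$ on $A$ transitively, the values at these zeros coincide, and $y_n$ is analytic. If $\cL_n$ were zero, $Y_n$ would have no pole on $A$, and by \eqref{phiY} no pole further out. Then $v$ would split $D_n$.

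Finally we multiply \eqref{phiY} by $d\tau/\tau$ and apply $\Res^+$. This gives \eqref{frobres}, by \eqref{resphi} and the residue theorem on $A$.
\end{proof}

We set
\[ g=\cL_n\tau^{-n}e,\qquad h=v-g=f+y_ne. \]
Thus $g,v$ is an eigenbasis of $D_\cris(D_n)$, and $h$ spans the Hodge line at level $m$.

\subsection{The monodromy of a cohomology class}

Specialize $z$ at $n$ and write $z=\sum_j\chi_jg^{3-j}v^{3+j}$. Then
\begin{equation}\label{chi}
\chi_j=(\cL_n\tau^{-n})^j\sum_{i\geq j}\binom{3+i}{3+j}(-Y_n)^{i-j}z_i.
\end{equation}
The same formula with $y_n$ in place of $Y_n$ gives the coefficients of $z$ in the basis $g^{3-j}h^{3+j}$.

\begin{defin}
The \emph{monodromy} of $c$ at $n$ is the sextic $N_n(c)=\sum_j\mu_jg^{3-j}v^{3+j}$, where $\mu_j$ is the residue of $\chi_j\,d\tau/\tau$ at the point $x=1$.
\end{defin}

\begin{lemma}\label{monodromy}
\begin{enumerate}
\item The sextic $N_n(c)$ depends only on $c_n\in H^1(W_n)$, and it is divisible by $h^3$. It vanishes if and only if the extension $c_n$ is de Rham.
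\item The form $\chi_j\,d\tau/\tau$ has residue $\mu_j$ at every zero of $\tau$ on $A$, and
\[ \Res^-\Big(\chi_j\dl\Big)=-\frac{(p-1)Q}{1-p\alpha_n^{-j}}\,\mu_j,\qquad \Res^+\Big(\chi_j\dl\Big)=pQ\,\frac{p-1}{p-\alpha_n^j}\,\mu_j. \]
\item If $c_n$ comes from the saturated submodule of sextics divisible by $v^3$, then $N_n(c)\in L\,h^3v^3$. The same holds with $g$ in place of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
A change of lift modifies $z$ by an element of $\nabla W_n$, and so modifies $z\,d\tau/\tau$ by an exact form. For $j<0$ the coefficient of $g^{3-j}h^{3+j}$ in $z$ is divisible by $\tau$, which gives the divisibility by $h^3$. The residue vanishes if and only if the connection on the extension is trivial over the field of formal Laurent series at $x=1$. This is Fontaine's criterion for being de Rham \cite{fontaine,berger}, and (1) follows.

The elements $(\gamma-1)z$ and $(\varphi-1)z$ also lie in $\nabla W_n$. The first fact shows that the residues at all the zeros agree, so that $\Res^+-\Res^-=(p-1)Q\mu_j$. The second, with \eqref{resphi}, shows that $\Res^+=p\alpha_n^{-j}\Res^-$, because $\varphi$ acts on the $j$-th basis vector by $\alpha_n^{-j}$. This proves (2). In (3) we can choose $z$ divisible by $v^3$.
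\end{proof}

The definition and the lemma apply equally to $\Sym^2D\otimes(\det D)^{-1}$, with quadratic forms in place of sextics and $h,v,g$ in place of their cubes.

From now on we view $g$ and $v$ as indeterminates. Then all the maps $N_n$ take values in the same four-dimensional space $V$ of sextics divisible by $h^3=(v-g)^3$. Let $\lambda\colon V\to L$ be the coefficient of $g^3h^3$ in the expansion in $g$ and $h$. On $\sum_{j=0}^3\lambda_jg^{3-j}h^{3+j}$ we have
\[ \lambda=\lambda_0,\qquad \mu_0=\lambda_0-4\lambda_1+10\lambda_2-20\lambda_3,\qquad \mu_2=\lambda_2-6\lambda_3,\qquad\mu_3=\lambda_3, \]
so $(\lambda,\mu_0,\mu_2,\mu_3)$ is a system of coordinates on $V$. We call $N_\tw=h^3v^3$ the \emph{twin vector}. It has
\begin{equation}\label{twincoord} \lambda=1,\qquad (\mu_0,\mu_1,\mu_2,\mu_3)=(-1,3,-3,1). \end{equation}

\section{The limit of the monodromy in large weight}\label{seclimit}

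\subsection{The limit matrices}

Fix an integer $k\geq 1$. For $M\geq 1$ set $E=(p-1)kp^M$ and $a=kp^MQ$, and define
\[ T=s^a(1-s)^{(p-1)a},\qquad J=a\int_0^sT\,\frac{ds}{s},\qquad B_j=\binom{jpa}{ja}. \]
Euler's beta integral gives $J(1)=1/B_1$. The coefficients of the polynomial $J$ are integer multiples of the numbers $a/l$ with $l\le pa$, so $\|J\|\le pk$. Since $T=(x-x^p)^{QE}$, we have $\|\tau^E-T\|\to0$ as $M\to\infty$.

For $\alpha\in L\cup\{\infty\}$ of large absolute value, set
\[ \theta=\frac{\alpha-1}{p\alpha-1},\qquad \omega_j=\frac{ds}{s-1}-\frac{1}{1-p\alpha^{-j}}\frac{ds}{s},\qquad \Psi=p\theta\,\frac JT-1. \]
Consider the endomorphism of $V$ given in coordinates by
\begin{equation}\label{G}
\begin{aligned}
\lambda'&=\lambda,\\
\mu_0'&=\mu_0+\sum_{j=1}^3\binom{3+j}{3}(1-\theta)^j\frac{p-1}{p-\alpha^j}\,\mu_j,\\
\mu_2'&=(p\theta/B_1)^2\big(\Res_1(T^{-2}\omega_2)\,\mu_2-6\,\Res_1(T^{-2}\Psi\omega_3)\,\mu_3\big),\\
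\mu_3'&=(p\theta/B_1)^3\,\Res_1(T^{-3}\omega_3)\,\mu_3.
\end{aligned}
\end{equation}
The entries of the last two lines are polynomials of bounded degree in $p\theta$ and the $(1-p\alpha^{-j})^{-1}$. Their coefficients are rational numbers that depend only on $a$ and are $p$-adically bounded as $M$ varies. \emph{We restrict $M$ to an infinite set along which these coefficients converge}, and we denote the limit of \eqref{G} by $G_k(\alpha)$. It is continuous in $\alpha$ at $\infty$, where $p\theta=1$.

\begin{prop}\label{limit}
For every $c\in H^1(W)$ and every $n\in\Sigma$,
\[ \lim_{M\to\infty}N_{n+E}(c)=G_k(\alpha_n)N_n(c). \]
\end{prop}

The proof occupies the rest of the section. We fix $n$ and set $n'=n+E$, which lies in $\Sigma$ for large $M$. We abbreviate $\alpha_n,\cL_n,Y_n,y_n$ to $\alpha,\cL,Y,y$. The notation $o(1)$ refers to $M\to\infty$. Note that $|E|\to0$, while the real number $E\cdot|E|$ stays bounded.

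\subsection{The limit of the second eigenvector}

Consider the analytic form on $A$
\[ \eta=\tau^n\big(y+(\partial_\kappa b)_n\big)\dl. \]

\begin{lemma}\label{reseta}
The residue of $\eta$ is $-pQ\theta\cL$.
\end{lemma}

\begin{proof}
Let $\beta(\kappa)$ and $U(\kappa)$ be the residues of the analytic forms $\tau^nb\,d\tau/\tau$ and $\tau^nu\,d\tau/\tau$. Multiply \eqref{comm} by $\tau^n\,d\tau/\tau$, apply $\Res^+$ and integrate by parts. This gives
\[ (p^{1-n}\delta(p)-1)\beta(\kappa)=(\kappa-n)U(\kappa). \]
Hence $\beta(n)=0$ and $(p\alpha-1)\beta'(n)=U(n)$. By \eqref{frobres}, the sum of $\beta'(n)$ and $\Res^-(\tau^nY\,d\tau/\tau)$ is $(p-1)Q\cL/(p\alpha-1)$. We obtain the residue of $\eta$ by subtracting $Q\cL$, since $\tau^ny=\tau^nY-\cL$.
\end{proof}

\begin{lemma}\label{limitY}
The following hold.
\begin{enumerate}
\item $\cL_{n'}=p\theta\cL/B_1+o(1)$.
\item $Y_{n'}=Y+\cL\tau^{-n}\Psi+o(1)$ for the norm $\|\cdot\|$.
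\item $Y_{n'}=Y-(1-\theta)\cL\tau^{-n}+o(1)$ on every circle in $A^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=\tau^{n'}(Y_{n'}-y)$. It is analytic on $A$; let $Z_0$ be its constant Laurent coefficient. Equation \eqref{ode}, at $n$ and at $n'$, gives
\begin{equation}\label{dZ}
dZ=-E\tau^{n'}\Big(y+\frac{b_{n'}-b_n}{E}\Big)\dl=-E\tau^E(\eta+E\eta'),
\end{equation}
where $\eta'$ is bounded on each closed subannulus of $A$, uniformly in $M$. By Lemma \ref{reseta} we can write $\eta=-pQ\theta\cL\,dx/x+dH$, with $H$ analytic on $A$. Since $QET\,dx/x=dJ$, we obtain
\[ dZ=p\theta\cL\,dJ-d(E\tau^EH)+pQ\theta\cL E(\tau^E-T)\frac{dx}{x}+E^2\tau^E\Big(H\dl-\eta'\Big). \]
The sum of the last two terms is exact, and its norm is $|E|\cdot o(1)$. Lemma \ref{primitive} gives
\begin{equation}\label{Zapprox} Z=Z_0+p\theta\cL J+o(1) \end{equation}
for the norm $\|\cdot\|$. All the terms are analytic on the circle $|x|=1$, so we can evaluate at $x=1$. We find $\cL_{n'}=Z_0+p\theta\cL/B_1+o(1)$.

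We show that $Z_0\to0$. On a circle in $A^-$ the function $\tau^E$ is exponentially small in $E$. By \eqref{dZ} and Lemma \ref{primitive}, we have $\tau^{n'}Y_{n'}=Z_0+o(1)$ there. Equation \eqref{frobres} at $n'$ becomes
\[ (p\alpha_{n'}-1)(QZ_0+o(1))=(p-1)Q(Z_0+p\theta\cL/B_1)+o(1). \]
The number $1/B_1=J(1)$ is bounded and $|\alpha_{n'}|\to\infty$, so $Z_0\to 0$. This proves (1). We obtain (2) by dividing \eqref{Zapprox} by $\tau^{n'}$.

On $A^+$ we write instead $\eta=-\theta\cL\,d\tau/\tau+dH^+$, which is possible by \eqref{resphi}. Then
\[ dZ=d(\theta\cL\tau^E-E\tau^EH^+)+E^2\tau^E\Big(H^+\dl-\eta'\Big). \]
On a circle in $A^+$, the absolute value of $\tau$ is a constant greater than $1$. Lemma \ref{primitive} gives $\tau^{-E}Z=\theta\cL+o(1)$ on that circle, which is (3).
\end{proof}

\subsection{The limit of the four coordinates}

\begin{proof}(of Proposition \ref{limit})
We mark with a prime the quantities attached to $n'$. The functions $z_j$ are analytic in $\kappa$, so their specializations at $n'$ converge to those at $n$, uniformly on closed subannuli.

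The coordinate $\lambda$ is the value at $x=1$ of $\sum_{i\geq0}\binom{3+i}{3}(-y_n)^iz_i$. By \eqref{ode} we have $y_n(1)=-b_n(1)/n$. Hence $\lambda'\to\lambda$.

By Lemma \ref{monodromy}(2), $pQ\mu_0'=\Res^+(\chi_0'\,d\tau/\tau)$. By \eqref{chi} and Lemma \ref{limitY}(3), on a circle in $A^+$ we have
\[ \chi_0'\to\sum_{j=0}^3\binom{3+j}{3}(1-\theta)^j\chi_j. \]
A second application of Lemma \ref{monodromy}(2) gives the second line of \eqref{G}.

For $j=2,3$ we use $Q\mu_j'=\Res_1(\chi_j'\,d\tau/\tau)$. Formula \eqref{chi} and Lemma \ref{limitY}(1), (2) give, for the norm $\|\cdot\|$,
\[ \chi_3'=(p\theta/B_1)^3\,T^{-3}\chi_3+o(1),\qquad \chi_2'=(p\theta/B_1)^2\,T^{-2}(\chi_2-6\Psi\chi_3)+o(1). \]
By Lemma \ref{monodromy}(2), the form $\chi_j\,d\tau/\tau-Q\mu_j\omega_j$ has residue zero on $A^-$, and total residue zero in each of the $p-1$ discs that contain its poles. So it is the differential of a function $H_j$, analytic on $A$ outside smaller closed discs. This function does not depend on $M$.

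Let $\Phi$ be one of $T^{-3}$, $T^{-2}$, $T^{-2}\Psi$. Both $dT$ and $dJ$ have norm at most $|a|$, so $\|d\Phi\|\to0$. Therefore $\Res_1(\Phi\,dH_j)=-\Res_1(H_j\,d\Phi)\to0$, and
\[ \Res_1\Big(\Phi\chi_j\dl\Big)=Q\mu_j\,\Res_1(\Phi\,\omega_j)+o(1). \]
This gives the last two lines of \eqref{G}.
\end{proof}

\section{The twin lines satisfy no analytic relation}\label{norel}

In this section we only need $p\geq5$, and $k$ takes the two values $1$ and $(p+1)/2$. We write $G_k=G_k(\infty)$. Define a linear form on $V$ by
\[ \xi_\alpha=(\lambda+\mu_0)\circ G_k(\alpha). \]
It does not depend on $k$. It is continuous in $\alpha$ at $\infty$, and $\xi_\infty=\lambda+\mu_0$.

\begin{lemma}\label{euler}
If $\alpha\in L$ has sufficiently large absolute value, then $\xi_\alpha(N_\tw)\neq0$.
\end{lemma}

\begin{proof}
By \eqref{twincoord}, $\xi_\alpha(N_\tw)$ is the sum over $j=1,2,3$ in the second line of \eqref{G}. We have $|1-\theta|=p$. The term $j=1$ has absolute value $p|\alpha|^{-1}$, and the other two are $O(|\alpha|^{-2})$.
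\end{proof}

\begin{lemma}\label{orbit}
The maps $G_k$ are invertible. The lines through the vectors $G_{k_1}^{-1}\cdots G_{k_r}^{-1}N_\tw$, for $r\geq 0$, are Zariski-dense in the hyperplane $\xi_\infty=0$.
\end{lemma}

\begin{proof}
For $\alpha=\infty$, the map \eqref{G} fixes $\lambda$ and $\mu_0$, and both $\omega_2$ and $\omega_3$ equal $\omega_\infty=ds/(s(s-1))$. The rational forms that we meet below have poles only at $s=0$ and $s=1$, so $\Res_1$ is the opposite of the residue $\Res_0$ at $s=0$. In particular $\Res_1(T^{-j}\omega_\infty)=B_j$. The action on the last two coordinates is
\begin{equation}\label{twobytwo}
(\mu_2,\mu_3)\mapsto\Big(\frac{B_2\mu_2-6\vartheta\mu_3}{B_1^2},\ \frac{B_3\mu_3}{B_1^3}\Big),\qquad\text{where }\ \vartheta=\Res_1(T^{-3}J\omega_\infty)-B_2.
\end{equation}

By Legendre's formula, $(p-1)v_p(B_j)$ is the sum of the digits of $j(p-1)k$ in base $p$. So the valuations of $(B_1,B_2,B_3)$ are $(1,1,1)$ for $k=1$ and $(1,2,1)$ for $k=(p+1)/2$. The two diagonal entries of \eqref{twobytwo} have valuations $(-1,-2)$ in the first case and $(0,-2)$ in the second, for every $M$. Hence the $G_k$ are invertible.

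Let $\mathbf G\subset\GL_2$ be the Zariski closure of the semigroup generated by the two $G_k^{-1}$, acting on $(\mu_2,\mu_3)$. It is a group of triangular matrices. The two pairs of valuations are linearly independent, so $\mathbf G$ surjects onto the diagonal torus and contains a torus $\mathbf T$ of dimension two.

We claim that $(-3,1)$ is not an eigenvector of $G_1$. It is enough to show that, for $k=1$, the number $B_2+2\vartheta-B_3/B_1$ is a $p$-adic unit. Here $a$ is a power of $p$, so for $j\le3$
\[ B_j/p=\binom{jpa-1}{ja-1}\equiv(-1)^{j-1}\pmod p. \]
We have
\[ \omega_\infty=\frac{1}{(p-1)a}\frac{dT}{T}-\frac{p}{p-1}\frac{ds}{s}. \]
Multiplying by $T^{-2}$ gives $\Res_1(T^{-2}ds/s)=-(p-1)B_2/p$. Integration by parts gives $\Res_1(T^{-4}J\,dT)=\frac a3\Res_1(T^{-2}ds/s)$. Therefore
\[ \vartheta=-\frac{B_2}{3p}+\frac{p}{p-1}\Res_0\Big(T^{-3}J\frac{ds}{s}\Big)-B_2. \]
The residue at $0$ involves only the coefficients of $J$ in degrees $l\le3a<pa$, and these are $p$-integral. Thus $\vartheta\equiv1/3$ and $B_2+2\vartheta-B_3/B_1\equiv-1/3$ modulo $p$. This proves the claim.

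One of the two eigenlines of $\mathbf T$ is $\mu_3=0$. The vectors $(-3,1)$ and $G_1(-3,1)$ are independent and do not lie on it. So one of them lies on neither eigenline, and has a dense $\mathbf T$-orbit. We conclude that the vectors of the statement are dense in the affine plane $\lambda=1$, $\mu_0=-1$.
\end{proof}

We can now prove the local theorem. We state it for several families at once, as the application requires.

\begin{thm}\label{local}
Let $D_1,\dots,D_q$ be admissible families over the same $\Omega$ and $\Sigma$, with associated modules $W_i$. For each $i$, let $c_i\colon L^4\to H^1(W_i)$ be a linear map such that $N_{i,n}=N_n\circ c_i\colon L^4\to V$ is bijective for all $n\in\Sigma$. Let $F_i\in\cO(\Omega)[w_1,\dots,w_4]$ be non-zero homogeneous polynomials. Then there exists $n\in\Sigma$ such that
\[ F_i\big(n;N_{i,n}^{-1}N_\tw\big)\neq0\qquad\text{for all }i. \]
\end{thm}

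\begin{proof}
Let $\alpha_{i,n}$ be the number $\alpha_n$ for $D_i$. Let $F_{i,n}$ be the polynomial $F_i(n;\cdot)\circ N_{i,n}^{-1}$ on $V$. After removing finitely many elements from $\Sigma$, we can assume that every $F_{i,n}$ is non-zero, that every $G_k(\alpha_{i,n})$ is invertible, and that Lemma \ref{euler} applies to every $\alpha_{i,n}$. Write
\[ F_{i,n}=\xi_{\alpha_{i,n}}^{\,d_i(n)}P_{i,n}, \]
with $P_{i,n}$ not divisible by $\xi_{\alpha_{i,n}}$. Suppose that the conclusion fails. Lemma \ref{euler} gives
\begin{equation}\label{vanish}\prod_iP_{i,n}(N_\tw)=0\qquad\text{for all }n\in\Sigma.\end{equation}

Let $\Sigma_0$ be the subset of $\Sigma$ on which $\sum_id_i(n)$ is minimal. Take $n\in\Sigma_0$ and let $n'=n+E$ be as in Section \ref{seclimit}. As $M\to\infty$ we have $\xi_{\alpha_{i,n'}}\to\xi_\infty$, and Proposition \ref{limit} gives
\[ F_{i,n'}\to F_{i,n}\circ G_k(\alpha_{i,n})^{-1}=\xi_\infty^{\,d_i(n)}\cdot\big(P_{i,n}\circ G_k(\alpha_{i,n})^{-1}\big). \]
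The last factor is not divisible by $\xi_\infty$. Divisibility passes to the limit, so $d_i(n')\le d_i(n)$ for large $M$. By minimality these are equalities. Hence $n'\in\Sigma_0$ for large $M$, and
\begin{equation}\label{Plimit} P_{i,n'}\to P_{i,n}\circ G_k(\alpha_{i,n})^{-1}. \end{equation}

We deduce that, for all $n\in\Sigma_0$, all $r\geq0$ and all $k,k_1,\dots,k_r$,
\[ \prod_iP_{i,n}\big(G_k(\alpha_{i,n})^{-1}G_{k_1}^{-1}\cdots G_{k_r}^{-1}N_\tw\big)=0. \]
For $r=0$, apply \eqref{vanish} at $n'$ and use \eqref{Plimit}. For $r>0$, apply the case $r-1$ at $n'$ to the sequence $k_1,\dots,k_r$, and use \eqref{Plimit} together with $G_{k_1}(\alpha_{i,n'})\to G_{k_1}$.

By Lemma \ref{orbit}, the homogeneous polynomial $\prod_iP_{i,n}\circ G_k(\alpha_{i,n})^{-1}$ vanishes on the hyperplane $\xi_\infty=0$. Then $\xi_\infty$ divides one of its factors, a contradiction.
\end{proof}

\section{The Zariski closure of a family through a symmetric cube curve}\label{global}

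We return to the setting of the introduction and assume (gen).

\subsection{The deformation spaces}

Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $N_0p\infty$. The representation $\ovl\rho=\Sym^3\ovl\rho_1$ is absolutely irreducible. If $\rho$ is a symplectic lift of $\ovl\rho$, its similitude character is the product of a Teichm\"uller lift and a character $\langle\nu\rangle$ with pro-$p$ image. We call $\rho\otimes\langle\nu\rangle^{-1/2}$ the \emph{normalization} of $\rho$. We normalize the lifts of $\ovl\rho_1$ in the same way, using the determinant. Normalization commutes with $\Sym^3$.

The ring $R$ classifies the normalized symplectic deformations of $\ovl\rho$ to $G$. It is topologically generated by the traces. Let $\fX_1$ be the rigid space of normalized deformations of $\ovl\rho_1$. The symmetric cube defines a morphism $\fX_1\to\fX$.

The Kim--Shahidi lift \cite{kimsha} is interpolated in \cite[Section 12]{conti} by a morphism from $C$ to a $\GSp_4$-eigenvariety, whose tame level is divisible only by the primes of $N_0$. (The construction is written for one component of the weight space, and is the same on the others.) On crystalline points this morphism sends a refinement to its symmetric cube. By assumption its image lies in $\cS$. The Galois pseudocharacters of the two eigenvarieties give morphisms $C\to\fX_1$ and $\cS\to\fX$, which are compatible with the two symmetric cube maps.

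\subsection{Twin points on $C$}

We use the following consequence of the ghost conjecture of Bergdall and Pollack.

\begin{thm}\label{ghost}\cite[Theorem 1.15 and Section 9]{ltxz}
Assume \textnormal{(gen)}. Every non-ordinary irreducible component of the spectral curve of $\ovl\rho_1$ is the zero locus of a Fredholm series with the following property. At every weight, its Newton polygon is that of the ghost series, with the slope zero part removed, stretched by a positive constant.
\end{thm}

The component $C$ surjects onto a component of the spectral curve. So every positive slope that occurs at some weight on the eigencurve of $\ovl\rho_1$ occurs at the same weight on $C$.

\begin{lemma}\label{twins}
There exist $\Omega$ and $\Sigma$ as in Section \ref{prelim}, and open discs $\cY_1,\dots,\cY_q$ in the eigencurve of $\ovl\rho_1$, with the following properties.
\begin{enumerate}
\item The function $\kappa=\text{weight}-1$ identifies each $\cY_i$ with $\Omega$.
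\item The $(\varphi,\Gamma)$-module of the Galois representation on $\cY_i$ is a twist of an admissible family $D_i$.
\item For every $n\in\Sigma$, the points $x_{i,n}\in\cY_i$ above $n$ are classical and $p$-old, and the twin of at least one of them lies on $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a positive slope $\sigma$ that occurs at some integer weight. Over a small disc around this weight, the locus of slope $\sigma$ on the reduced eigencurve of $\ovl\rho_1$ is finite and generically \'etale. We pass to a smaller disc $\Omega$, centred at a large integer $n_*$ over which it is \'etale, and enlarge $L$. Then this locus is a disjoint union of copies $\cY_i$ of $\Omega$.

For large $n$, the points of weight $n+1$ and slope $\sigma$ or $n-\sigma$ are classical \cite{coleman}. They are $p$-old, because a $p$-new form has slope $(n-1)/2$. Passing to the twin exchanges the two slopes. So the slope $n-\sigma$ occurs, and by Theorem \ref{ghost} it occurs on $C$. This gives (3).

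The local representation at $x_{i,n}$ is crystalline and irreducible, so both of its refinements are non-critical. After shrinking $\Omega$ around $n_*$, the triangulation extends over $\cY_i$ \cite{kpx,liu}. We twist by the inverse of its second parameter to obtain $D_i$.
\end{proof}

In the notation of Section \ref{prelim}, the refinement of $x_{i,n}$ is the line of $g$, and that of its twin is the line of $v$.

\subsection{Tangent spaces}

We still write $x_{i,n}$ for the images of this point in $\fX_1$ and in $\fX$. Let $\rho_1$ be its two-dimensional representation and set $\mathrm{Ad}^{2j}=\Sym^{2j}\rho_1\otimes(\det\rho_1)^{-j}$. The adjoint representation of $\Sym^3\rho_1$ on $\mathfrak{sp}_4$ is $\mathrm{Ad}^2\oplus\mathrm{Ad}^6$.

\begin{lemma}\label{selmer}
The spaces $\fX_1$ and $\fX$ are smooth at $x_{i,n}$, of dimensions $2$ and $6$. Their tangent spaces are $H^1(G,\mathrm{Ad}^2)$ and $H^1(G,\mathrm{Ad}^2)\oplus H^1(G,\mathrm{Ad}^6)$. The monodromy at $p$ is injective on both summands.
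\end{lemma}

\begin{proof}
Newton and Thorne \cite[Theorem A]{newtho} prove that the adjoint Bloch--Kato Selmer group of a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n$ over a CM field vanishes, provided that the Galois image over the $p$-cyclotomic tower is enormous. Our form is not CM. So its symmetric cube is cuspidal, and the image is enormous because its Zariski closure contains $\Sym^3\SL_2$. We apply the theorem to a twist of a quadratic base change, and obtain $H^1_f(\Q,\mathrm{Ad}^{2j})=0$ for $j=1,3$.

By purity, $H^1_f=H^1$ at the primes different from $p$, and $H^1_f=H^1_g$ at $p$. By Lemma \ref{monodromy}(1) the monodromy is injective on $H^1(G,\mathrm{Ad}^{2j})$, which therefore has dimension at most $j+1$. For $j=1,3$, the $(-1)$-eigenspace of complex conjugation on $\mathrm{Ad}^{2j}$ has dimension $j+1$. The global Euler characteristic formula now shows that $H^1$ has dimension $j+1$ and that $H^2$ vanishes.
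\end{proof}

The function $\kappa$ is the difference of the two Sen weights, so it extends to a neighbourhood of $x_{i,n_*}$ in $\fX_1$. Hence the maps $\cY_i\to\fX_1\to\fX$ are immersions of smooth spaces near this point. After shrinking $\Omega$, we find an open polydisc $\cU_i\subset\fX$ with coordinates $(\kappa,w_0,w)$, where $w=(w_1,\dots,w_4)$, in which
\[ \fX_1=\{w=0\},\qquad \cY_i=\{w_0=0,\ w=0\}. \]
The six coordinate vector fields along $\cY_i$ define classes in the cohomology of the adjoint representation over $\Omega$. We restrict them to $G_{\Q_p}$, and choose the integer $m$ of Section \ref{prelim} for all of them. The $\mathrm{Ad}^6$-components of $\partial/\partial w_1,\dots,\partial/\partial w_4$ define a linear map
\[ c_i\colon L^4\to H^1(W_i). \]
By Lemma \ref{selmer}, the map $N_{i,n}=N_n\circ c_i$ is bijective for every $n\in\Sigma$.

\subsection{The branch of $\cS$ through a twin point}

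Let $\phi$ be a non-zero analytic function on $\cU_i$. Take its non-zero homogeneous part of lowest degree in $w$, divide it by the largest possible power of $w_0$, and set $w_0=0$. The result is a non-zero homogeneous polynomial $F\in\cO(\Omega)[w]$. We call it the \emph{initial form} of $\phi$.

\begin{prop}\label{branch}
Suppose that the twin $x'$ of $x_{i,n}$ lies on $C$, and let $x''$ be its image in $\cS$. If the pullback of $\phi$ to $\cS$ vanishes near $x''$, then $F(n;N_{i,n}^{-1}N_\tw)=0$.
\end{prop}

\begin{proof}
The refinement at $x''$ is the symmetric cube of the refinement $v$. It is non-critical, and it is regular because $\alpha_{i,n}$ is not a root of unity. The deformations to which the corresponding triangulation lifts are classified by a quotient $\cO^\tw$ of $\widehat\cO_{\fX,x_{i,n}}$ \cite[Section 2.3]{bellchen}. In a refined family, such as the one on $\cS$, the triangulation of a regular non-critical point extends to a neighbourhood \cite{liu}. So the map to $\widehat\cO_{\cS,x''}$ factors through $\cO^\tw$.

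By Lemma \ref{monodromy}(3), the two components of a tangent vector of $\cO^\tw$ have monodromy in $L\,hv$ and in $L\,h^3v^3$. By Lemma \ref{selmer}, the tangent space of $\cO^\tw$ has dimension at most $2$. On the other hand $\widehat\cO_{\cS,x''}$ has dimension $2$. It is finite over $\cO^\tw$, because it is finite over the completed local ring of the weight space, and the Sen weights give coordinates on the latter. We conclude that $\cO^\tw$ is regular of dimension $2$ and injects into $\widehat\cO_{\cS,x''}$. In particular $\phi=0$ in $\cO^\tw$.

The ring $\cO^\tw/(w)$ has a tangent space of dimension at most $1$. It maps to $\widehat\cO_{C,x'}$, where $\kappa-n$ is not nilpotent, so it is a discrete valuation ring. Its tangent line has monodromy $L\,hv$, whereas that of $\cY_i$ has monodromy $L\,hg$. Hence $w_0$ is non-zero in $\cO^\tw/(w)$.

It follows that $w=\varepsilon\ell$, where $\varepsilon$ is a regular parameter of $\cO^\tw$ and $\ell\in(\cO^\tw)^4$ has a non-zero value $\ell(0)$ at the closed point. The vector $\ell(0)$ is the $w$-component of a tangent vector of $\cO^\tw$, so it is proportional to $N_{i,n}^{-1}N_\tw$.

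Write the part of lowest degree $d$ of $\phi$ as $w_0^{d'}\tilde F(\kappa,w_0;w)$, with $\tilde F(\kappa,0;w)=F$. We divide the equation $\phi=0$ by $\varepsilon^d$ and reduce it modulo $\varepsilon$. This gives $w_0^{d'}\tilde F(\kappa,w_0;\ell)=0$ in the domain $\cO^\tw/(w)$. We cancel $w_0^{d'}$ and evaluate at the closed point to obtain $F(n;\ell(0))=0$.
\end{proof}

\subsection{Density}

\begin{thm}\label{main}
The image of $\cS$ lies in a unique irreducible component $\fX^\circ$ of $\fX$. This component has dimension $6$, and the image of every non-empty open subset of $\cS$ is Zariski-dense in it.
\end{thm}

\begin{proof}
Since $\cS$ is irreducible, its image lies in some irreducible component $\fX^\circ$. Discard the indices $i$ for which no $x_{i,n}$ with $n\in\Sigma$ has its twin on $C$. This does not affect Lemma \ref{twins}(3). Each remaining polydisc $\cU_i$ is smooth and connected and meets the image of $\cS$. So it is contained in $\fX^\circ$ and meets no other component. This gives the uniqueness and the dimension.

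Let $\mathfrak Z$ be a proper closed analytic subset of $\fX^\circ$ that contains the image of a non-empty open subset of $\cS$. By irreducibility it contains the image of all of $\cS$. It contains no $\cU_i$, so there are non-zero functions $\phi_i$ on $\cU_i$ that vanish on $\mathfrak Z\cap\cU_i$. Let $F_i$ be their initial forms. By Lemma \ref{twins}(3) and Proposition \ref{branch}, for every $n\in\Sigma$ there is an $i$ such that $F_i(n;N_{i,n}^{-1}N_\tw)=0$. This contradicts Theorem \ref{local}.
\end{proof}

\begin{rem}
The proof applies whenever $p\geq5$, the image of $\ovl\rho_1$ contains $\SL_2(\F_p)$, and $C$ satisfies the conclusion of Lemma \ref{twins}. See \cite{wang} for extensions of the ghost theorem to non-generic residual representations.
\end{rem}

\section{The image of the Galois representation of a family}\label{image}

Let $I$ be a family on $\cS$ in the sense of \cite[Section 5]{conti}, with scalars extended to $L$. It is an irreducible component of the locus of bounded slope over a small open weight disc. Its ring $\I^\circ$ of functions bounded by $1$ is a Noetherian domain of Krull dimension $3$. Let $\rho_I\colon G\to\GSp_4(\I^\circ)$ be the normalized representation of the family. Let $R_I$ be the image of the corresponding map $R\to\I^\circ$. It is the compact $\cO$-algebra topologically generated by the traces of $\rho_I$.

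The irreducible components of $\fX$ correspond to the minimal primes of $R$ that do not contain $p$ \cite[Section 2.3]{conrad}. Let $\fp$ be the one attached to $\fX^\circ$.

\begin{cor}\label{imagecor}
\begin{enumerate}[label=(\roman*)]
\item We have $R_I=R/\fp$, and this ring has Krull dimension $7$. If $\ovl\rho$ is unobstructed, then $R_I=R$ is a ring of power series in six variables over $\cO$.
\item The representation $\rho_I$ is conjugate to the universal deformation modulo $\fp$. Its kernel is contained in the kernel of every representation parametrized by $\fX^\circ$.
\item Let $B\subset\I^\circ$ be a Noetherian subring over which $\I^\circ$ is finite. No conjugate of the image of the family, normalized or not, contains a principal congruence subgroup of $\Sp_4(B)$ of non-zero level.
\end{enumerate}
\end{cor}

\begin{proof}
The family $I$ contains a non-empty open subset of $\cS$. By Theorem \ref{main}, an element of $R$ vanishes on $I$ if and only if it vanishes on $\fX^\circ$, that is, if and only if it lies in $\fp$. The domain $R/\fp$ is flat over $\cO$ and its generic fibre has dimension $6$. In the unobstructed case $R$ is formally smooth and $\fp=0$. This proves (i), and (ii) follows.

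Suppose that a conjugate of the image contains the congruence subgroup of level $\mathfrak a\neq0$. Normalization does not change the elements of similitude $1$, so the traces of this subgroup lie in $R_I$. The product of two unipotent elements attached to opposite long roots, with parameters $a_1$ and $a_2$, has trace $4+a_1a_2$. Hence $a_1^2B\subset R_I$ for a non-zero $a_1\in\mathfrak a$.

Let $B'$ be the subring of $\I^\circ$ generated by $B$ and $R_I$. It is finite over $B$. It is also finite over $R_I$, because $a_1^2B'$ is an ideal of the Noetherian ring $R_I$. So $B$ and $R_I$ have the same Krull dimension. This is absurd, since these dimensions are $3$ and $7$.
\end{proof}

Part (iii) applies in particular to the ring $\I_0^\circ$ fixed by the self-twists, over which the Galois level of \cite{conti} is defined.

\end{document}
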